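\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lemma}[prop]{Lemma}
\numberwithin{prop}{section}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\PSL}{\mathrm{PSL}_2}
\newcommand{\PGL}{\mathrm{PGL}_2}
\newcommand{\PGaL}{\mathrm{P\Gamma L}_2}
\newcommand{\ot}{\mathbin{\overline{\otimes}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\supp}{supp}

\title[W$^*$-superrigidity of $\PSL(K)$]{W$^*$-superrigidity of the group $\PSL(K)$ for an infinitely generated field $K$}
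\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a countable field which is neither finitely generated nor algebraic over a finite field. We prove that the group $\PSL(K)$ is determined among all groups by its von Neumann algebra. It is also superrigid for measure equivalence and for von Neumann equivalence. The main step is to show that every von Neumann self-coupling of $\PSL(K)$ gives rise to a random semilinear permutation of the projective line.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $\Gamma$ be a countable group. Its von Neumann algebra $L\Gamma$ is generated by the unitaries $u_g$ of the left regular representation. The group $\Gamma$ is \emph{W$^*$-superrigid} if every countable group $\Lambda$ with $L\Lambda \cong L\Gamma$ is isomorphic to $\Gamma$. Which groups have this property is a central problem on von Neumann algebras, going back to Connes \cite{Co82}. We settle it for the simple groups $\PSL(K)$ over all countable fields $K$ that are not finitely generated.\footnote{Finite generation is always meant in the sense of fields. Thus $\QQ$ and $\QQ(x)$ are finitely generated, while $\overline{\QQ}$ is not.}

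These groups have the Haagerup property \cite{GHW}, so they have no infinite subgroups with property (T). They do not contain two commuting non-amenable subgroups either. The two customary sources of rigidity are therefore missing.

\subsection*{Couplings}
Let $M$ be a von Neumann algebra with a faithful normal semifinite trace $\Tr$. A \emph{fundamental domain} for a group action on $M$ is a projection whose translates sum to $1$. A \emph{coupling} of two countable groups $\Gamma$ and $\Lambda$ consists of commuting trace preserving actions $\sigma$ of $\Gamma$ and $\rho$ of $\Lambda$ on such an algebra, each having a fundamental domain of finite trace. It is a \emph{self-coupling} if $\Lambda = \Gamma$.

Two groups admitting a coupling are called \emph{von Neumann equivalent}. This notion is due to Ishan, Peterson and Ruth \cite{IPR}. Commutative couplings give Gromov's measure equivalence. An isomorphism $L\Gamma \cong L\Lambda$ gives a coupling on the algebra $B(\ell^2\Gamma)$.

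\subsection*{Main results}
If the infinite field $K$ is algebraic over a finite field then $\PSL(K)$ is a locally finite group with infinite conjugacy classes. Its von Neumann algebra is the hyperfinite $\mathrm{II}_1$ factor, so it is not W$^*$-superrigid. Among infinitely generated fields this is the only exception.

\begin{theorem}
\label{thm:W}
Let $K$ be a countable field which is neither finitely generated nor algebraic over a finite field, and let $\Gamma = \PSL(K)$. Let $\Lambda$ be any countable group and $\alpha : L\Lambda \to L\Gamma$ be a $*$-isomorphism. Then there are a group isomorphism $\pi : \Lambda \to \Gamma$ and a unitary $w \in L\Gamma$ such that
$$\alpha(u_\lambda) = w^* u_{\pi(\lambda)} w \quad \forall \lambda \in \Lambda.$$
\end{theorem}

The entire von Neumann equivalence class can be described as well. Recall the semilinear group $\PGaL(K) = \PGL(K) \rtimes \Aut(K)$.

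\begin{theorem}
\label{thm:vNE}
Let $K$ be as in Theorem \ref{thm:W}. The following conditions on a countable group $\Lambda$ are equivalent:
\begin{itemize}
\item $\Lambda$ is von Neumann equivalent to $\PSL(K)$,
\item $\Lambda$ is measure equivalent to $\PSL(K)$, and
\item there is a homomorphism $\Lambda \to \PGaL(K)$ with finite kernel whose image contains $\PSL(K)$ as a subgroup of finite index.
\end{itemize}
\end{theorem}

In particular the field and its automorphisms can be read from the factor.

\begin{cor}
\label{cor:out}
Let $K$ be as in Theorem \ref{thm:W}. If $K'$ is a countable field with $L(\PSL(K')) \cong L(\PSL(K))$ then $K' \cong K$. Moreover
$$\Out(L(\PSL(K))) \cong (K^*/K^{*2}) \rtimes \Aut(K).$$
\end{cor}

\subsection*{Examples}
\begin{enumerate}
\item The group $\PSL(\overline{\QQ})$ is W$^*$-superrigid. The outer automorphism group of its factor is the absolute Galois group of $\QQ$.
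\item The theorems apply to every infinite algebraic extension of $\QQ$. Adjoining the square roots of an arbitrary infinite set of primes gives continuum many pairwise non-isomorphic factors.
\item The theorems apply to $\QQ(x_1,x_2,\ldots)$, to $\overline{\FF}_p(t)$ and to the perfect closure of $\FF_p(t)$. Characteristic two is allowed throughout.
\end{enumerate}

\subsection*{Self-couplings}
Both theorems are derived from the following statement, which involves only the group $\PSL(K)$ itself.

\begin{theorem}
\label{thm:taut}
Let $K$ be as in Theorem \ref{thm:W} and let $M$ be a self-coupling of $\Gamma = \PSL(K)$. Then there is a projection valued measure $E \mapsto [E] \in M$ on the group $\PGaL(K)$ satisfying
$$\sigma_g \rho_h [E] = [h E g^{-1}] \quad \forall g,h \in \Gamma.$$
\end{theorem}

The group $\Gamma$ contains a lattice $S$ in a product of two non-amenable groups. A spectral gap argument shows that the coupling carries $S$, up to a small error, into $\PGL(F)$ for a finitely generated subfield $F$. Nothing of the kind can hold for all of $\Gamma$. We locate the failure on the abelian subgroup of translations, and this forces the coupling to match Borel subgroups with Borel subgroups. The outcome is a matrix of projections indexed by the projective line. Its entries commute because two points have an infinite stabilizer while three points have a trivial one. It remains to study an ordinary random permutation, and a parallelogram argument shows it to be semilinear.

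\subsection*{Related work}
The first W$^*$-superrigid groups are the generalized wreath products of Ioana, Popa and Vaes \cite{IPV}. Further examples include left-right wreath products \cite{BV}, amalgamated free products \cite{CI} and wreath-like products with property (T) \cite{CIOS}. Connes conjectured that all property (T) groups with infinite conjugacy classes are W$^*$-superrigid. This was disproved independently by OpenAI and by Zhou, see \cite{Zhou}. In the positive direction, recent preprints treat property (T) lattices over local fields of characteristic zero \cite{OAI} and mapping class groups \cite{MCG}. None of these results covers the groups of Theorem \ref{thm:W}.

Measure equivalence rigidity was established by Furman for higher rank lattices \cite{Fur} and by Kida for mapping class groups \cite{Kida}. Theorem \ref{thm:taut} is a non-commutative form of the property called \emph{tautness} in \cite{BFS}.

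The closest work on the same groups is that of Peterson and Thom \cite{PT}. They classified the characters of $\PSL(K)$ for every infinite field $K$, and hence its representations in finite factors. This does not address which other groups generate the factor $L(\PSL(K))$. Drimbe, Hoff and Ioana \cite{DHI} showed that irreducible lattices such as $\PSL(\ZZ[1/2])$ have prime factors.

\subsection*{Further questions}
\begin{enumerate}
\item Our proof gives no information on finitely generated fields, since it exhausts $K$ by proper subfields. Does Theorem \ref{thm:vNE} hold for $K = \QQ(x)$?
\item Is there an analogue for anisotropic forms, such as the group $\mathrm{SO}_3$ over the real algebraic numbers? Our argument depends on unipotent elements.
\end{enumerate}

\subsection*{Synopsis}
The formalism of observables is set up in \S\ref{sec:obs}. The required facts on subgroups of $\PSL(K)$ are collected in \S\ref{sec:subgroups}. The spectral gap argument occupies \S\ref{sec:gap}. In \S\ref{sec:borel} we construct the matrix of projections and prove that its entries commute. Theorem \ref{thm:taut} is proved in \S\ref{sec:semilinear}, and the remaining results in \S\ref{sec:final}.

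\subsection*{Scientific acknowledgements}
Several ideas used below come from earlier work. Invariant observables are a reformulation of Popa's intertwining-by-bimodules \cite{Po06}. The argument of \S\ref{sec:gap} is a variant of Popa's spectral gap rigidity \cite{Po08}. Commuting subgroups were used to rule out approximations of equivalence relations in \cite{GT}, and the ambient product of an irreducible lattice was used to study its factor in \cite{DHI}. The passage from self-couplings to arbitrary couplings in \S\ref{sec:final} adapts Furman's method \cite{Fur}, see also \cite{Kida,BFS}. For group factors the self-coupling in question corresponds to the comultiplication of \cite{IPV}.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Observables}
\label{sec:obs}

Let $\Lambda$ be a countable group with a trace preserving action $\rho$ on $(M,\Tr)$. Assume that there is a fundamental domain $p$ of finite trace, and normalize $\Tr(p) = 1$. Let $H$ be a group with a trace preserving action $\sigma$ commuting with $\rho$.

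\subsection*{Traces on fixed point algebras}

\begin{lemma}
\label{lem:trace}
Suppose that a trace preserving action of a countable group has a fundamental domain $f$, possibly of infinite trace. Then $x \mapsto \Tr(fxf)$ is a faithful normal trace on the fixed point algebra. It does not depend on $f$.
\end{lemma}
\begin{proof}
Let $f'$ be any fundamental domain and $x$ be a fixed element. Summing over the group gives
$$\|xf\|_2^2 = \sum_g \|g(f')xf\|_2^2 = \sum_g \|f' x\, g^{-1}(f)\|_2^2 = \|x^* f'\|_2^2.$$
This proves both the trace property and the independence of $f$. If $xf = 0$ then $x$ kills every translate of $f$, so that $x = 0$.
\end{proof}

In particular all fundamental domains of a given action have the same trace. The algebra $\cN = M^\Lambda$ has the $H$-invariant tracial state $\tau(x) = \Tr(pxp)$.

Let $Y$ be a countable $\Lambda$-set. Let $M_Y = (\ell^\infty(Y) \ot M)^\Lambda$ be the algebra of bounded families $(a_y)_{y \in Y}$ in $M$ with $\rho_\lambda(a_y) = a_{\lambda y}$. Lemma \ref{lem:trace} provides it with the $H$-invariant trace
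$$\Tr_Y(a) = \sum_{y \in Y} \Tr(p a_y p).$$
This trace is semifinite, since the projections $\sum_\lambda \delta_{\lambda y} \otimes \rho_\lambda(p)$ for $y \in Y$ have trace one and sum to $1$. The group $H$ acts unitarily on the Hilbert space $\HH(Y) = L^2(M_Y, \Tr_Y)$, whose norm is denoted $\|\cdot\|$. We regard $\cN$ as the subalgebra of constant families in $M_Y$.

\subsection*{Operations on observables}
An \emph{observable on $Y$} is a positive element $a \in M_Y$ whose \emph{mass}
$$|a| = \sum_{y \in Y} a_y$$
is bounded. In that case $|a| \in \cN$ and $\Tr_Y(a) = \tau(|a|)$. The observable is \emph{full} if $|a| = 1$. It is \emph{sharp} if the $a_y$ are pairwise orthogonal projections. If $M$ is commutative then a full sharp observable is just an equivariant measurable map to $Y$.

\begin{lemma}
\label{lem:vector}
Let $z \in \cN$ be an $H$-invariant projection. If there is a non-zero $H$-invariant vector $\xi \in \HH(Y)$ with $z\xi = \xi$, then there is a non-zero $H$-invariant observable on $Y$ with mass supported under $z$.
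\end{lemma}
\begin{proof}
For small $\delta > 0$ the spectral projection $e = 1_{(\delta,\infty)}(\xi\xi^*) \le z$ is non-zero, invariant and of finite trace. So $x = \sum_y e_y$ is a non-zero invariant element of $L^1(\cN)$. Take $z_0 e z_0$ where $z_0 = 1_{(0,C]}(x)$ and $C$ is large.
\end{proof}

An observable can be restricted to a $\Lambda$-invariant subset. It can be pushed forward along an equivariant map by summing over the fibers, and this preserves the mass. Observables $a$ on $Y$ and $b$ on $Y'$ determine the \emph{product} observable
$$(y,y') \mapsto a_y^{1/2} b_{y'} a_y^{1/2}$$
on $Y \times Y'$. Its mass is bounded by a multiple of $|a|$. All three operations preserve $H$-invariance.

Let $Y^{(2)}$ be the set of ordered pairs of distinct points of $Y$. Two observables $a$ and $b$ on $Y$ are \emph{compatible} if their product vanishes on $Y^{(2)}$, that is, if $a_y b_{y'} = 0$ whenever $y \neq y'$. A family of observables is compatible if any two members, equal or not, are compatible. The \emph{join} of a compatible family $\mathcal{F}$ is given by
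$$e_y = \bigvee_{a \in \mathcal{F}} \supp(a_y).$$
It is a sharp observable, and it is fixed by every element of $H$ that preserves $\mathcal{F}$.

For full sharp observables $a$ and $b$ on $Y$ consider the vector
$$c(a,b) = (a_y b_{y'})_{y \ne y'} \in \HH(Y^{(2)}).$$

\begin{lemma}
\label{lem:distance}
Full sharp observables $a,a',b,b'$ on $Y$ satisfy
$$\|a-b\|^2 = 2\|c(a,b)\|^2 \quad \text{and} \quad \|c(a,b) - c(a',b')\| \le \|a-a'\| + \|b-b'\|.$$
\end{lemma}
\begin{proof}
For $x \in M_Y$ the family $(a_y x_{y'})_{y,y'}$ has norm $\|x\|$ in $\HH(Y \times Y)$, because $\sum_y a_y^2 = 1$. Taking adjoints gives the same for $(x_y a_{y'})_{y,y'}$. The inequality follows. Moreover $(a_y b_{y'})_{y,y'}$ is a unit vector whose diagonal part has squared norm $\Tr_Y(ab)$. As $\|a-b\|^2 = 2 - 2\Tr_Y(ab)$, the equality follows.
\end{proof}

\subsection*{Vanishing of invariant observables}
Assume now that $H$ is countable and that $\sigma$ has a fundamental domain $q$, possibly of infinite trace. This assumption passes to subgroups of $H$.

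\begin{prop}
\label{prop:vanish}
Let $Y$ be a countable $\Lambda$-set. There are no non-zero $H$-invariant observables on $Y$, and no non-zero $H$-invariant vectors in $\HH(Y)$, in each of the following cases.
\begin{enumerate}
\item $\Tr(q) < \infty$ and all $\Lambda$-orbits in $Y$ are infinite.
\item $H$ is infinite and all stabilizers in $Y$ are finite.
\item $H$ is non-amenable and all stabilizers in $Y$ are amenable.
\end{enumerate}
In the last case $\HH(Y)$ does not even have almost invariant vectors.
\end{prop}
\begin{proof}
By Lemma \ref{lem:vector} it suffices in the first two cases to consider an invariant observable $a$.

In Case (1) the trace $\tau'(x) = \Tr(qxq)$ on $M^H$ is finite, faithful and $\Lambda$-invariant. So $y \mapsto \tau'(a_y)$ is a finite $\Lambda$-invariant measure on $Y$. It must be zero.

In Case (2) we have $\Tr(a_y) = \sum_\lambda \Tr(p a_{\lambda y} p) \le |\Lambda_y| \Tr_Y(a) < \infty$. On the other hand $\Tr(a_y) = \sum_{h \in H} \Tr(q a_y q)$. Hence $a_y = 0$.

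In Case (3) almost invariant vectors would give an $H$-invariant state on $M_Y$. The algebra $M_Y$ is the product of the algebras $M^{\Lambda_y}$ over a set of orbit representatives. Averaging with an invariant mean on each $\Lambda_y$ gives a unital positive $H$-equivariant map $M \to M_Y$. We obtain an $H$-invariant state on $M$. Its restriction to the copy of $\ell^\infty(H)$ generated by the translates of $q$ is an invariant mean, which is a contradiction.
\end{proof}

\section{Subgroups of the group $\PSL(K)$}
\label{sec:subgroups}

From now on $K$ is a countable field which is neither finitely generated nor algebraic over a finite field. Denote
$$\Gamma = \PSL(K), \quad G = \PGL(K) \quad \text{and} \quad \overline{G} = \PGaL(K).$$
These groups act on the projective line $P = K \cup \{\infty\}$. The action of $G$ is sharply $3$-transitive and that of $\Gamma$ is $2$-transitive. We use the subgroups
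$$B = \{x \mapsto t^2 x + u\}, \quad U = \{x \mapsto x+u\} \quad \text{and} \quad T = \{x \mapsto t^2 x\}$$
of $\Gamma$, where $t \in K^*$ and $u \in K$. Thus $B = \Gamma_\infty$ and $T = \Gamma_0 \cap \Gamma_\infty$. The stabilizer in $\Gamma$ of any two points of $P$ is infinite.

\subsection*{Subfields and quadratic forms}
For a finitely generated subfield $F \subset K$ put
$$Y_F = G/\PGL(F).$$
Let $Z$ be the set of non-zero binary quadratic forms over $K$, up to scalars, which are not proportional to the square of a linear form over $K$. An element of $Z$ is determined by its zero set on the projective line over $\overline{K}$. This set is either a pair of points or, in characteristic two, a single point outside $P$. There is an obvious equivariant map $P^{(2)} \to Z$.

All $\Gamma$-orbits in $P$, $Z$ and $Y_F$ are infinite, since the infinite simple group $\Gamma$ has no fixed points in these sets.

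\begin{lemma}
\label{lem:groups}
The following hold for the group $G$.
\begin{enumerate}
\item All stabilizers in $Y_F^{(2)}$ are virtually solvable.
\item Every infinite virtually solvable subgroup fixes a point of $P$ or of $Z$.
\item All stabilizers in $Z^{(2)}$ are finite.
\end{enumerate}
\end{lemma}
\begin{proof}
Proper algebraic subgroups of $\PGL$ are virtually solvable. Suppose that $\PGL(F) \cap g^{-1}\PGL(F)g$ is Zariski dense. Conjugation by $g$ takes a dense set of $F$-points to $F$-points, so it is defined over $F$. Every $F$-automorphism of the algebraic group $\PGL$ is conjugation by an element of $\PGL(F)$. Hence $g \in \PGL(F)$. This proves Item (1).

The fixed points of a non-trivial element $x \mapsto (ax+b)/(cx+d)$ of $G$ are the zeros of the form $cx^2 + (d-a)xy - by^2$. Let $D \le G$ be infinite and virtually solvable. The identity component of its Zariski closure is a torus, a unipotent group or a Borel subgroup. Intersect $D$ with this component, and in the last case pass to the commutator subgroup. The result is a non-trivial normal subgroup of $D$ whose non-trivial elements all have the same fixed points. So $D$ preserves the corresponding form up to scalars. Item (2) follows.

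Consider two distinct elements of $Z$. If their zero sets together contain at least three points then the common stabilizer is finite. Otherwise the union is $\{\xi,\eta\}$, where $\xi \notin P$ is the double root of an irreducible form. The common stabilizer fixes both $\xi$ and $\eta$. But a non-trivial element of $G$ fixing $\xi$ has this irreducible form as its form of fixed points, so it cannot fix $\eta$. This proves Item (3).
\end{proof}

\subsection*{Vectors fixed by the Borel subgroup}

\begin{lemma}
\label{lem:2trans}
Let $\xi$ be a $B$-invariant vector in a unitary representation of $\Gamma$. Let $\xi^\Gamma$ be its projection to the subspace of $\Gamma$-invariant vectors. Then $\langle g\xi,\xi\rangle = \|\xi^\Gamma\|^2$ for all $g \in \Gamma \setminus B$.
\end{lemma}
\begin{proof}
We may assume that the representation has no non-zero invariant vectors. Put $\xi_{g\infty} = g\xi$. By $2$-transitivity $\langle \xi_x,\xi_{x'}\rangle$ equals a constant $c$ for all $x \neq x'$. The averages of the vectors $\xi_x$ over two finite subsets of $P$ of size at least $n$ have inner product $c + O(1/n)$. So these averages converge, as the size of the subset grows, to a single vector of squared norm $c$. This vector is $\Gamma$-invariant. Hence $c = 0$.
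\end{proof}

\subsection*{A lattice in a product}
If $K$ has characteristic zero put $S = \PSL(\ZZ[1/2])$. If $K$ has characteristic $\ell > 0$ choose a transcendental element $t \in K$ and put $S = \PSL(\FF_\ell[t,t^{-1}])$. In both cases $S \le \Gamma$. By reduction theory \cite[\S I.3.2]{Mar} the group $S$ is a lattice in the product $G_1 \times G_2$ given respectively by
$$\PSL(\RR) \times \PSL(\QQ_2) \quad \text{or} \quad \PSL(\FF_\ell((t))) \times \PSL(\FF_\ell((t^{-1}))).$$
Each factor $G_i$ contains a discrete free subgroup of rank two. The group $S$ is non-amenable and contains the element $x \mapsto -1/x$. The subgroup $U_S = U \cap S$ is infinite.

\section{The lattice $S$ and finitely generated subfields}
\label{sec:gap}

Let $M$ be a self-coupling of $\Gamma$. Observables are equivariant for the action $\rho$, and invariance refers to the action $\sigma$.

Let $b$ be a full sharp observable on the $\Gamma$-set $G$. For example, take $b_g = \rho_g(p)$ for $g \in \Gamma$ and $b_g = 0$ otherwise. Let $b^F$ denote its push-forward to $Y_F$.

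\begin{theorem}
\label{thm:gap}
Let $\varepsilon > 0$. For every sufficiently large finitely generated subfield $F \subset K$ there is an $S$-invariant vector $\xi \in \HH(Y_F)$ with $\|\xi - b^F\| \le \varepsilon$.
\end{theorem}

We first observe that the choice of $b$ does not matter in the limit. This uses only the action $\rho$.

\begin{lemma}
\label{lem:converge}
Any two full sharp observables $a$ and $b$ on $G$ satisfy $\|a^F - b^F\| \to 0$ as $F$ increases to $K$.
\end{lemma}
\begin{proof}
Write $\bar g = g\PGL(F)$. The trace property in $M_G$ gives
\begin{align*}
\Tr_{Y_F}(b^F a^F b^F) &= \sum_{g \in G} \Tr(p\, b^F_{\bar g} a_g b^F_{\bar g}\, p) = \sum_{g \in G} \Tr(p\, a_g b^F_{\bar g} a_g\, p) \\
&= \sum_{g^{-1}h \in \PGL(F)} \Tr(p\, a_g b_h a_g\, p).
\end{align*}
The last expression increases to $\Tr(p) = 1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Put $\mathbf{G} = G_1 \times G_2$. Let $\mathcal{D} \subset \mathbf{G}$ be a fundamental domain for right multiplication by $S$, with Haar measure normalized to one. Consider the induced algebra
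$$\widetilde{M} = \{ f \in L^\infty(\mathbf{G}) \ot M \: : \: f(gs) = \sigma_{s^{-1}} f(g) \quad \forall s \in S\}$$
with the trace $\int_{\mathcal{D}} \Tr f(g) \, \mathrm{d}g$. The group $\mathbf{G}$ acts on it by left translations $\widetilde\sigma$, and $\rho$ acts pointwise. These actions commute and preserve the trace. For $x \in M$ let $\widetilde{x} \in \widetilde{M}$ be the element equal to $x$ on $\mathcal{D}$. Then $\widetilde{p}$ is a fundamental domain of trace one for $\rho$. So \S\ref{sec:obs} applies to $\widetilde{M}$, and the resulting representation $\widetilde{\HH}(Y)$ of $\mathbf{G}$ is induced from the representation $\HH(Y)$ of $S$.

Let $q_S \in M$ be a fundamental domain for $\sigma_{|S}$. Sending $\varphi \in L^\infty(\mathbf{G})$ to the function $g \mapsto \sum_{s \in S} \varphi(gs)\sigma_s(q_S)$ defines a normal unital $\mathbf{G}$-equivariant homomorphism $L^\infty(\mathbf{G}) \to \widetilde{M}$. Therefore every discrete subgroup of $\mathbf{G}$ has a fundamental domain in $\widetilde{M}$.

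Let $Q_i \subset G_i$ be a basis of a discrete free subgroup of rank two. The disjoint union of the countably many sets $Y_F^{(2)}$ has amenable stabilizers by Lemma \ref{lem:groups}. Case (3) of Proposition \ref{prop:vanish} yields a constant $\kappa > 0$, independent of $F$, such that
\begin{equation}
\label{eq:gap}
\kappa \|c\| \le \max_{s \in Q_i} \|\widetilde\sigma_s c - c\| \quad \forall c \in \widetilde{\HH}(Y_F^{(2)}), \; i \in \{1,2\}.
\end{equation}

Write $a = \widetilde{b}^F$ and $\delta_F = \max_{s \in Q_1 \cup Q_2} \|\widetilde\sigma_s a - a\|$. Lemma \ref{lem:converge} shows that $\delta_F \to 0$. Let $g \in G_2$ be arbitrary. As $g$ commutes with $Q_1$, the elements of $Q_1$ move $\widetilde\sigma_g a$ by at most $\delta_F$. By Lemma \ref{lem:distance} they move the vector $c(a,\widetilde\sigma_g a)$ by at most $2\delta_F$. The same lemma and (\ref{eq:gap}) now give
$$\|\widetilde\sigma_g a - a\| = \sqrt{2}\, \|c(a,\widetilde\sigma_g a)\| \le 3\delta_F/\kappa.$$
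The same estimate holds for $g \in G_1$. So the entire $\mathbf{G}$-orbit of $a$ lies within distance $6\delta_F/\kappa$ of $a$. The vector of minimal norm in the closed convex hull of this orbit is $\mathbf{G}$-invariant. It is therefore a constant function on $\mathbf{G}$, whose value is an $S$-invariant vector $\xi \in \HH(Y_F)$ with $\|\xi - b^F\| \le 6\delta_F/\kappa$.
\end{proof}

\begin{cor}
\label{cor:gap}
Let $\varepsilon > 0$. For some finitely generated subfield $F$ there is an $S$-invariant sharp observable $a$ on $Y_F$ with $\tau(1-|a|) \le \varepsilon$.
\end{cor}
\begin{proof}
The $S$-invariant observables on $Y_F$ form a compatible family by Lemma \ref{lem:groups} and Case (3) of Proposition \ref{prop:vanish}. Let $a$ be their join and $z = 1 - |a|$. Lemma \ref{lem:vector} shows that $z\xi = 0$ for every $S$-invariant vector $\xi$. Therefore
$$\tau(z) = \|z b^F\|^2 \le \|b^F - \xi\|^2.$$
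We conclude by Theorem \ref{thm:gap}.
\end{proof}

\section{The observable fixed by the Borel subgroup}
\label{sec:borel}

Let $M$ be a self-coupling of $\Gamma$. The purpose of \S\ref{sec:borel} is to prove the following.

\begin{theorem}
\label{thm:magic}
There are pairwise commuting projections $e_{x,\xi} \in M$ for $x,\xi \in P$ such that
$$\sum_{\xi \in P} e_{x,\xi} = \sum_{x \in P} e_{x,\xi} = 1 \quad \text{and} \quad \sigma_g\rho_h(e_{x,\xi}) = e_{gx,h\xi} \quad \forall g,h \in \Gamma.$$
For each $x \in P$ the family $(e_{x,\xi})_\xi$ is the only full $\Gamma_x$-invariant observable on $P$.
\end{theorem}

\subsection*{Observables fixed by translations}

\begin{prop}
\label{prop:nopairs}
Every $U_S$-invariant observable on $Z$ is zero.
\end{prop}
\begin{proof}
By Lemma \ref{lem:groups} and Case (2) of Proposition \ref{prop:vanish}, two observables on $Z$ are compatible as soon as they are fixed by a common infinite subgroup. Let $f$ be the join of all $U_S$-invariant observables on $Z$. It is $U$-invariant since $U$ is abelian. So $f$ is also the join of all $U$-invariant observables, and as such it is $B$-invariant.

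Any two translates $\sigma_g f$ and $\sigma_h f$ are fixed by the infinite group $\Gamma_{g\infty} \cap \Gamma_{h\infty}$. Hence the translates of $f$ form a compatible family. Their join is $\Gamma$-invariant, so it vanishes by Case (1) of Proposition \ref{prop:vanish}.
\end{proof}

Since $P^{(2)}$ maps to $Z$, it follows that the $U_S$-invariant observables on $P$ form a compatible family. Let $e$ be their join. It is $B$-invariant by the argument just given for $f$.

\begin{lemma}
\label{lem:under}
Let $Y$ be a $\Gamma$-set with virtually solvable stabilizers. The mass of any $U_S$-invariant observable on $Y$ is supported under $|e|$.
\end{lemma}
\begin{proof}
We may assume that $Y$ is a single orbit. By Lemma \ref{lem:groups} it either has finite stabilizers, or maps equivariantly to $Z$, or maps equivariantly to $P$. In the first two cases the observable is zero by Propositions \ref{prop:vanish} and \ref{prop:nopairs}. In the third case its push-forward is supported under $e$.
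\end{proof}

\begin{prop}
\label{prop:full}
The observable $e$ is full.
\end{prop}
\begin{proof}
Consider the $B$-invariant projection $s = 1 - |e| \in \cN$. Fix $\varepsilon > 0$. Let $F$ and $a$ be as in Corollary \ref{cor:gap} and put $z = |a|$.

Let $\mathcal{F}$ be the family of all $U_S$-invariant observables on $Y_F$ with mass supported under $s$. Restrict the product of two members to $Y_F^{(2)}$. The mass of the result is supported under $s$, and also under $1-s$ by Lemmas \ref{lem:groups} and \ref{lem:under}. So $\mathcal{F}$ is compatible. Its join $f$ satisfies $|f| \le s$. As before $f$ is $U$-invariant, hence equal to the join of the $U$-invariant members of $\mathcal{F}$, hence $B$-invariant.

We claim that $f$ is close to the vector $as$. The observable $sas$ belongs to $\mathcal{F}$, so that $fsas = sas$. Since $f = fs$ we get
$$\langle as, f\rangle = \Tr_{Y_F}(fsas) = \tau(zs) = \|as\|^2.$$
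As $\|f\|^2 \le \tau(s)$, this gives $\|f - as\|^2 \le \tau(s) - \tau(zs) \le \varepsilon$.

Let $g \in S$ be the element $x \mapsto -1/x$ and put $s' = \sigma_g(s)$. Then $\sigma_g(as) = as'$. The space $\HH(Y_F)$ has no non-zero $\Gamma$-invariant vectors by Case (1) of Proposition \ref{prop:vanish}. So $\langle \sigma_g f, f\rangle = 0$ by Lemma \ref{lem:2trans}, and therefore
$$|\tau(szs')| = |\langle as', as\rangle| \le 2\sqrt{\varepsilon}.$$
On the other hand, Lemma \ref{lem:2trans} applied to the vector $s \in L^2(\cN)$ gives $\tau(ss') \ge \tau(s)^2$. Altogether $\tau(s)^2 \le 2\sqrt{\varepsilon} + \varepsilon$. As $\varepsilon$ is arbitrary, $s = 0$.
\end{proof}

\subsection*{Commutativity}

\begin{proof}[Proof of Theorem \ref{thm:magic}]
Put $e_{g\infty,\xi} = \sigma_g(e_\xi)$. These projections are well defined and equivariant, and $\sum_\xi e_{x,\xi} = 1$ by Proposition \ref{prop:full}.

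Let $a$ be any $\Gamma_x$-invariant observable on $P$. By the definition of $e$ each $a_\xi$ is supported under $e_{x,\xi}$. If $a$ is full it follows that $a_\xi = e_{x,\xi}|a|e_{x,\xi} = e_{x,\xi}$. This is the uniqueness statement.

The space $\HH(P)$ has no non-zero $\Gamma$-invariant vectors. Lemma \ref{lem:2trans} gives $\Tr_P(e\,\sigma_g(e)) = 0$ for $g \notin B$. Hence
\begin{equation}
\label{eq:columns}
e_{x,\xi}\, e_{x',\xi} = 0 \quad \text{whenever } x \neq x'.
\end{equation}
Exchange the roles of $\sigma$ and $\rho$, and let $e'_{\xi,x}$ be the resulting projections. By (\ref{eq:columns}) the family $(e_{x,\xi})_x$ is a $\Gamma_\xi$-invariant observable for the exchanged coupling. So $e_{x,\xi} \le e'_{\xi,x}$. The opposite inequality holds by symmetry. Therefore $\sum_x e_{x,\xi} = 1$.

Finally fix $x \neq x'$ and consider the elements
$$y_{\xi,\eta,\xi'} = e_{x,\xi'}\, e_{x',\eta}\, e_{x,\xi}.$$
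The family $y^*y$ is a full observable on $P^3$ fixed by the infinite group $\Gamma_x \cap \Gamma_{x'}$. It vanishes on triples of distinct points by Case (2) of Proposition \ref{prop:vanish}. It also vanishes if $\eta \in \{\xi,\xi'\}$ by (\ref{eq:columns}). Thus $e_{x,\xi'} e_{x',\eta} e_{x,\xi} = 0$ whenever $\xi \ne \xi'$. This means that $e_{x',\eta}$ commutes with every $e_{x,\xi}$.
\end{proof}

\section{Random permutations of the projective line}
\label{sec:semilinear}

Let $M$ be a self-coupling of $\Gamma$. The projections of Theorem \ref{thm:magic} generate an algebra $L^\infty(\Omega,m)$, where $\Omega$ is the group of all permutations of $P$ and $m$ is given by the trace. The projection $e_{x,\xi}$ corresponds to the set $\{\theta : \theta(x) = \xi\}$, and the two actions become $\theta \mapsto h\theta g^{-1}$. Our task is to show that $m$ is concentrated on $\overline{G}$.

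The group $\Gamma$ acts freely on triples of distinct points. So both actions have fundamental domains in $\Omega$. These have finite measure by Lemma \ref{lem:trace}. Hence $\Omega$ is itself a self-coupling of $\Gamma$, and all previous results apply to it.

\subsection*{Increments}
Consider the subsets
$$\Omega_B = \{\theta \: : \: \theta(\infty) = \infty\} \quad \text{and} \quad \Omega_T = \{\theta \in \Omega_B \: : \: \theta(0) = 0\}.$$
By $2$-transitivity, a fundamental domain for either action of $B$ on $\Omega_B$, or of $T$ on $\Omega_T$, is a fundamental domain for the corresponding action of $\Gamma$ on $\Omega$. So $\Omega_B$ and $\Omega_T$ are self-couplings of $B$ and $T$. The three quotients $\Gamma \backslash \Omega$, $B \backslash \Omega_B$ and $T \backslash \Omega_T$ coincide. Let $\PP$ be the normalized measure on this space.

For $\theta \in \Omega_B$, $u \in K$ and $r \in K^*$ put
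$$D(u,r) = \theta(u+r) - \theta(u) \in K^*.$$
Ratios of such increments are random variables on $B \backslash \Omega_B$. Their joint law does not change if every $D(u,r)$ is replaced by $D(t^2u + v, t^2 r)$, for fixed $t \in K^*$ and $v \in K$.

We regard $K$ as an affine space over a finitely generated subfield $F$. An \emph{$F$-line} is a subset $y + Fd$ with $d \neq 0$, and its direction is $Fd$. The first lemma says that $\theta$ is likely to take parallel segments to parallel segments.

\begin{lemma}
\label{lem:parallel}
Let $r \in K^*$ and $\varepsilon > 0$. Every sufficiently large finitely generated subfield $F$ satisfies
$$\PP\left( \frac{D(u,rt^2)}{D(0,rt^2)} \notin F \right) \le \varepsilon \quad \forall u \in K, \; t \in K^*.$$
\end{lemma}
\begin{proof}
By invariance it suffices to treat $t = 1$. Put $\delta = \varepsilon/18$. Let $g_\theta \in G$ be the element that agrees with $\theta$ at $0$, $1$ and $\infty$. The map $\theta \mapsto g_\theta$ is a full sharp observable on $G$. By Theorem \ref{thm:gap} every sufficiently large $F$ satisfies
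$$\PP\left(g_{\theta s} \notin g_\theta \PGL(F)\right) \le \delta \quad \forall s \in S.$$
We may also assume that $\PP(D(0,r)/D(0,1) \notin F) \le \delta$.

Work in the coupling $\Omega_B$. Consider the full sharp observable
$$l(\theta) = g_\theta(F) = \theta(0) + F\, D(0,1)$$
on the set of $F$-lines. It satisfies $\|\sigma_s l - l\|^2 \le 2\delta$ for all $s \in U_S$. The closed convex hull of its $U_S$-orbit contains an invariant vector $\xi$, and $\|\xi - l\|^2 \le 2\delta$. Each $\xi(\theta)$ is a non-negative function on $F$-lines with sum at most one. Let $L(\theta)$ be the line on which this function exceeds $1/2$, if there is one. The partially defined map $L$ is equivariant and $U_S$-invariant. It is defined and equal to $l$ with probability at least $1 - 8\delta$.

Let $n \in U$ be the translation by $u$. The map $\theta \mapsto L(\theta n)$ is also equivariant and $U_S$-invariant. We claim that $L(\theta)$ and $L(\theta n)$ almost surely have the same direction when both are defined. The stabilizer in $B$ of two lines with different directions contains no non-trivial translation. So it is abelian and fixes some point $y \in K$, and hence the element $\{y,\infty\}$ of $Z$. Thus the set of such pairs of lines maps $B$-equivariantly to $Z$. If the claim failed, extending equivariantly from $\Omega_B$ to $\Omega$ would produce a non-zero $U_S$-invariant observable on $Z$. This contradicts Proposition \ref{prop:nopairs}.

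The line $l(\theta n)$ has direction $F\,D(u,1)$. So $D(u,1)/D(0,1) \in F$ with probability at least $1 - 16\delta$. Each of the ratios $D(u,r)/D(u,1)$ and $D(0,r)/D(0,1)$ lies in $F$ with probability at least $1 - \delta$. The result follows.
\end{proof}

The second lemma provides segments whose images are not parallel. The affine group of $K$ is amenable, so it preserves some mean $\mathfrak{m}$ on the set $K$. This mean vanishes on finite sets.

\begin{lemma}
\label{lem:transverse}
Let $r,r' \in K^*$. Every finitely generated subfield $F$ satisfies
$$\int \PP\left( \frac{D(0,r't^2)}{D(0,r)} \in F\right) \mathrm{d}\mathfrak{m}(t) = 0.$$
\end{lemma}
\begin{proof}
The squares generate the field $K$ if the characteristic is not two, and a field isomorphic to $K$ otherwise. Subfields of finitely generated fields are finitely generated. So the squares meet infinitely many cosets of $F^*$. In other words all $T$-orbits in $K^*/F^*$ are infinite.

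Work in the coupling $\Omega_T$. For $x \in K^*$ let $b^x$ be the observable $\theta \mapsto \theta(x)F^*$ on $K^*/F^*$. The weak integral $\int b^{r't^2} \, \mathrm{d}\mathfrak{m}(t)$ is a $T$-invariant vector in $\HH(K^*/F^*)$. It vanishes by Case (1) of Proposition \ref{prop:vanish}. Its inner product with $b^r$ is the quantity in question.
\end{proof}

\subsection*{Parallelograms}

\begin{prop}
\label{prop:additive}
For almost every $\theta \in \Omega_B$ the map $\theta - \theta(0)$ is additive on $K$.
\end{prop}
\begin{proof}
Fix $r \in K^*$ and put $\beta(v) = \PP(D(v,r) \neq D(0,r))$. We need to show that $\beta = 0$. By translation invariance the function $\beta$ is even and subadditive on $K$.

Let $r' \in K^*$ and $\varepsilon > 0$. Choose $F$ satisfying Lemma \ref{lem:parallel} for both $r$ and $r'$. For $v = r't^2$ consider the identity
$$D(v,r) - D(0,r) = D(r,v) - D(0,v).$$
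With probability at least $1 - 2\varepsilon$ the left hand side lies in $F\,D(0,r)$ and the right hand side lies in $F\,D(0,v)$. If moreover $D(0,v)/D(0,r) \notin F$ then both sides are zero. Lemma \ref{lem:transverse} gives $\int \beta(r't^2) \, \mathrm{d}\mathfrak{m}(t) \le 2\varepsilon$. As $\varepsilon$ is arbitrary and $\mathfrak{m}$ is translation invariant,
$$\int \beta(r'(t+j)^2) \, \mathrm{d}\mathfrak{m}(t) = 0 \quad \forall j \in \{-1,0,1\}.$$
If the characteristic is not two then subadditivity and the identity
$$2 = (t+1)^2 + (t-1)^2 - 2t^2$$
give $\beta(2r') = 0$. In characteristic two the identity $1 = (t+1)^2 + t^2$ gives $\beta(r') = 0$. Since $r'$ is arbitrary, $\beta = 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:taut}]
For $x = g\infty$ put $U_x = gUg^{-1}$. This group acts simply transitively on $P \setminus \{x\}$. By Proposition \ref{prop:additive} almost every $\theta \in \Omega_B$ normalizes $U$. By invariance almost every $\theta \in \Omega$ satisfies
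$$\theta U_x \theta^{-1} = U_{\theta(x)} \quad \forall x \in P.$$
We show that every such $\theta$ lies in $\overline{G}$. After composing with an element of $G$ we may assume that $\theta$ fixes $0$, $1$ and $\infty$. Then $\theta$ is additive. It commutes with the element $x \mapsto x+1$ of $U_\infty$ taking $0$ to $1$, and with the element $x \mapsto x/(x+1)$ of $U_0$ taking $\infty$ to $1$. These two elements generate a group containing $x \mapsto -1/x$. So $\theta(1/x) = 1/\theta(x)$ for all $x \in K^*$. By Hua's theorem \cite[Theorem 1.15]{Artin} an additive bijection of a field that fixes $1$ and preserves inverses is an automorphism.

We conclude that $m$ is concentrated on $\overline{G}$. The inclusion $L^\infty(\Omega,m) \subset M$ is the required projection valued measure.
\end{proof}

\section{Superrigidity}
\label{sec:final}

Let $\Lambda$ be any countable group and $M$ be a coupling of $\Gamma$ and $\Lambda$. Let $q$ and $p$ be fundamental domains for $\Gamma$ and $\Lambda$ respectively. After passing to the subalgebra generated by their translates we may assume that $M$ has separable predual.

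\subsection*{From self-couplings to couplings}

\begin{prop}
\label{prop:furman}
There are a $\Gamma \times \Lambda$-invariant abelian subalgebra $L^\infty(X) \subset M$, a homomorphism $\pi : \Lambda \to \overline{G}$ and a measurable map $\psi : X \to \overline{G}$ such that almost everywhere
$$\psi(g\lambda z) = g\,\psi(z)\,\pi(\lambda)^{-1} \quad \forall g \in \Gamma, \; \lambda \in \Lambda.$$
\end{prop}
\begin{proof}
Let $\Lambda$ act diagonally on tensor powers of $M$. Equip $M_2 = (M \ot M)^\Lambda$ with the trace of Lemma \ref{lem:trace}. The projections $\sum_\lambda \rho_\lambda(q \otimes p)$ and $\sum_\lambda \rho_\lambda(p \otimes q)$ are fundamental domains of trace $\Tr(p)\Tr(q)$ for the actions of $\Gamma$ on the two legs. So $M_2$ is a self-coupling of $\Gamma$. Let $e_{x,\xi} \in M_2$ be the projections of Theorem \ref{thm:magic}. By uniqueness the flip takes $e_{x,\xi}$ to $e_{\xi,x}$.

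Let $M_3 \subset M \ot M \ot M$ be the subalgebra fixed by $\Lambda$ and by the action of $\Gamma$ on the middle leg. This joint action has the fundamental domains $p \otimes q \otimes 1$ and $1 \otimes q \otimes p$, so $M_3$ carries a trace. The two fundamental domains of $M_2$, placed on the outer legs, have trace $\Tr(p)\Tr(q)^2$ in $M_3$. Thus $M_3$ is a self-coupling of $\Gamma$ via the outer legs. Let $e^{ij}$ denote the copy of $e$ on the legs $i$ and $j$. We have
\begin{equation}
\label{eq:compose}
e^{13}_{x,\eta} = \sum_{\xi \in P} e^{12}_{x,\xi}\, e^{23}_{\xi,\eta}\, e^{12}_{x,\xi},
\end{equation}
because both sides, as functions of $\eta$, are full $\Gamma_x$-invariant observables for $M_3$. In particular $e^{13}_{x,\eta}$ commutes with $e^{12}_{x,\xi}$.

Next let $x' \neq x$ and consider the elements
$$y_{\xi,\eta,\eta',\zeta} = e^{13}_{x',\eta'}\, e^{12}_{x,\xi}\, e^{13}_{x',\eta}\, e^{13}_{x,\zeta}.$$
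The sums $\sum_\xi y^*y$ form a full observable on $P^3$ for $M_3$, fixed by $\Gamma_x \cap \Gamma_{x'}$. So $y = 0$ when $\eta,\eta'$ and $\zeta$ are distinct, by Case (2) of Proposition \ref{prop:vanish}. The last factor of $y$ commutes with the others, so (\ref{eq:columns}) gives $y = 0$ when $\zeta \in \{\eta,\eta'\}$ as well. Summing over $\zeta$ shows that $e^{12}_{x,\xi}$ commutes with $e^{13}_{x',\eta}$.

Thus all the entries of $e^{12}$ commute with all the entries of $e^{13}$. Slicing the last two legs shows that the elements $(\mathrm{id} \otimes \omega)(e_{x,\xi})$ for $\omega \in M_*$ generate an abelian von Neumann algebra $A = L^\infty(X)$. It is $\Gamma \times \Lambda$-invariant. The slice map theorem and the flip give
$$e_{x,\xi} \in (A \ot M) \cap (M \ot A) = A \ot A.$$
By \S\ref{sec:semilinear} these projections define a measurable map $\Theta : X \times X \to \overline{G}$. Equivariance and (\ref{eq:compose}) say that almost everywhere
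$$\Theta(g\lambda z, h\lambda z') = h\,\Theta(z,z')\,g^{-1} \quad \text{and} \quad \Theta(z,z'') = \Theta(z',z'')\Theta(z,z').$$
For a generic point $z_0$ the map $\psi = \Theta(z_0,\cdot)$ is $\Gamma$-equivariant and $\Theta(z,z') = \psi(z')\psi(z)^{-1}$. The $\Lambda$-invariance of $\Theta$ implies that $\psi(\lambda z)^{-1}\psi(z)$ is almost everywhere equal to a constant $\pi(\lambda)$. The map $\pi$ is a homomorphism.
\end{proof}

For a Borel subset $E \subset \overline{G}$ let $[E] \in M$ be the projection corresponding to $\psi^{-1}(E)$. The group $\Aut(K)$ can be uncountable, so a further argument is needed to identify the image of $\pi$.

\begin{prop}
\label{prop:image}
The kernel of $\pi$ is finite and $\Gamma$ is a finite index subgroup of $\pi(\Lambda)$.
\end{prop}
\begin{proof}
Let $\varphi : \overline{G} \to \Aut(K)$ be the quotient map. For each $k \in K$ the function $z \mapsto \varphi(\psi(z))^{-1}(k)$ is a $\Gamma$-invariant observable on the $\Lambda$-set $K$. By Case (1) of Proposition \ref{prop:vanish} almost all of its values have finite orbits. As $k$ is arbitrary, every orbit of $\varphi\pi(\Lambda)$ in $K$ is finite. In particular the group $\varphi\pi(\Lambda)$ is residually finite.

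Let $F \subset K$ be an infinite finitely generated subfield. The group $C = \Aut(K/F)$ has countable index in $\overline{G}$ and commutes with the infinite simple group $\Gamma_F = \PSL(F)$. Let $g \in \overline{G}$ satisfy $[Cg] \neq 0$ and put $\pi' = g\pi(\cdot)g^{-1}$. We claim that $\Gamma_F \le \pi'(\Lambda)$.

The $\Gamma$-translates of $[Cg]$ are pairwise orthogonal, so $\Tr[Cg] \le \Tr(q)$. A non-zero projection of finite trace has a finite stabilizer in $\Lambda$, by the computation in Case (2) of Proposition \ref{prop:vanish}. So the group $\Lambda_0 = \pi'^{-1}(C)$ is finite. In particular $\ker \pi$ is finite.

The projections corresponding to the double cosets $Ch\pi(\Lambda)$ lie in $\cN$ and sum to $1$. The group $\Gamma_F$ permutes these double cosets and preserves $\tau$. Having no proper subgroups of finite index, it fixes the double coset $Cg\pi(\Lambda)$. This means that $\Gamma_F \subset C\pi'(\Lambda)$. So the group $\Lambda_1 = \pi'^{-1}(\Gamma_F \times C)$ maps onto $\Gamma_F$ with kernel $\Lambda_0$. Every finite index subgroup of $\Lambda_1$ still maps onto $\Gamma_F$ and therefore has index at most $|\Lambda_0|$. Hence $\Lambda_1$ has a smallest finite index subgroup. By residual finiteness this subgroup maps trivially to $C$. Its image under $\pi'$ is $\Gamma_F$, which proves the claim.

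For almost every $z$ the claim applies to $g = \psi(z)$ and to all $F$ at once. The groups $\Gamma_F$ exhaust the normal subgroup $\Gamma$ of $\overline{G}$. Hence $\Gamma \le \pi(\Lambda)$.

Finally put $\Lambda' = \pi^{-1}(\Gamma)$ and let $E \subset \overline{G}$ be a Borel transversal for $\Gamma$. The projection $[E]$ is a fundamental domain for $\Gamma$, and its $\Lambda'$-translates cover $1$. A fundamental domain $p'$ for $\Lambda'$ therefore satisfies
$$[\Lambda:\Lambda']\Tr(p) = \Tr(p') \le \sum_{\lambda \in \Lambda'} \Tr(p'\rho_\lambda[E]) = \Tr[E] < \infty.$$
So $\Lambda'$ has finite index in $\Lambda$.
\end{proof}

\subsection*{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:vNE}]
Groups that differ by finite kernels and finite index are measure equivalent. Measure equivalence implies von Neumann equivalence. The remaining implication is the content of Propositions \ref{prop:furman} and \ref{prop:image}.
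\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:W}]
Put $N = L\Gamma$ and $v_\lambda = \alpha(u_\lambda)$. As $N$ is a factor, $\alpha$ preserves the trace and all non-trivial conjugacy classes of $\Lambda$ are infinite. Let $J$ be the canonical conjugation of $L^2N$. The algebra $M = B(L^2N)$ with the actions $\sigma_g = \Ad u_g$ and $\rho_\lambda = \Ad Jv_\lambda J$ is a coupling. Indeed the rank one projection onto $\CC 1$ is a fundamental domain for both actions.

Let $\pi$ and $\psi$ be as above. The finite normal subgroup $\ker\pi$ is trivial. The subgroup $\Lambda' = \pi^{-1}(\Gamma)$ has finite index, so its commutant in $L\Lambda$ is trivial. Therefore only the scalars in $M$ are fixed by $\Gamma \times \Lambda'$. The coset $\Gamma\psi(z)$ is $\Gamma \times \Lambda'$-invariant and hence almost everywhere constant. After multiplying $\psi$ on the right by a constant and conjugating $\pi$, we may assume that $\psi$ takes values in $\Gamma$. It follows that $\pi$ is an isomorphism of $\Lambda$ onto $\Gamma$.

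The projection $[\{1\}]$ is now a fundamental domain for $\Gamma$. It has rank one by Lemma \ref{lem:trace}, and it is fixed by every $\sigma_{\pi(\lambda)}\rho_\lambda$. A unit vector $w \in L^2N$ in its range satisfies
$$u_{\pi(\lambda)}\, w\, v_\lambda^* = \chi(\lambda)\, w \quad \forall \lambda \in \Lambda$$
for some homomorphism $\chi : \Lambda \to \CC^*$. This homomorphism is trivial since $\Lambda \cong \Gamma$ is perfect. The element $w^*w \in L^1(N)$ commutes with every $v_\lambda$, so $w^*w = 1$. Thus $w$ is a unitary in $N$ and $v_\lambda = w^*u_{\pi(\lambda)}w$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:out}]
Every isomorphism between groups $\PSL$ over infinite fields is induced by a field isomorphism followed by conjugation in $\PGL$, see \cite[Chapter IV]{Die}. Together with Theorem \ref{thm:W} this gives the first statement. It also identifies $\Out(\Gamma)$ with $(K^*/K^{*2}) \rtimes \Aut(K)$.

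The natural map $\Out(\Gamma) \to \Out(L\Gamma)$ is surjective by Theorem \ref{thm:W}. Suppose that an automorphism $\gamma$ of $\Gamma$ is implemented by a unitary of $L\Gamma$. Let $h$ lie in the Fourier support of this unitary. The set $\{\gamma(g)hg^{-1} : g \in \Gamma\}$ is finite. So $\gamma$ agrees with conjugation by $h$ on a finite index subgroup, which must be all of $\Gamma$. Hence the natural map is injective as well.
\end{proof}

\end{document}
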